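\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Very weak solutions exist for all exponents but one]{Existence of very weak solutions to the $p$-Laplace system for all exponents but one}
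\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine for which $q<p$ the $p$-Laplace system with right hand side $\dv f$ has a solution in $W^{1,q}_0$ for every $f\in L^{q/(p-1)}$. For $p\ne2$ this is the case for all $q\ge\max\{1,p-1\}$ except a single explicit exponent $q_*(p)$. At that exponent a generic $f$ admits no solution, not even locally. Below it there is always a solution obeying the Calder\'on--Zygmund estimate, although that estimate is known to fail for energy solutions.

Existence below $q_*(p)$ extends to measurable coefficients and to steady power-law fluids. On a smaller range it holds for every scalar operator with $p$-growth and $p$-coercivity. The proofs combine convex integration with a one-sided div--curl inequality, which is obtained from a nested family of obstacle problems.
\end{abstract}

\keywords{very weak solution, $p$-Laplace system, existence, non-existence, convex integration, div--curl inequality, power-law fluid}
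\subjclass[2020]{35J92, 35J57, 35A01, 35D30, 76A05}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, let $N\in\mathbb N$ and $p\in(1,\infty)$. This paper is about the existence of a map $u:\Omega\to\R^N$ with
\begin{equation}\label{sys}
-\dv A(x,\nabla u)=-\dv f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
when $f:\Omega\to\R^{N\times n}$ is too rough for the energy method. The system is understood in the sense of distributions. Here $A$ is a Carath\'eodory mapping such that, for some $c_1,c_2>0$, almost all $x$ and all $\eta$,
\begin{align}
A(x,\eta)\cdot\eta&\ge c_1|\eta|^p-c_2,\label{coer}\\
|A(x,\eta)|&\le c_2(1+|\eta|)^{p-1}.\label{grow}
\end{align}
The model case is the $p$-Laplace system, where $A$ equals
\[
S(\eta):=|\eta|^{p-2}\eta .
\]
If $A$ is monotone, every $f\in L^{p'}$ admits a solution in $W^{1,p}_0$. The system makes sense for much rougher data, which raises the following question.
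\begin{equation}\tag{$\mathcal Q$}\label{Q}
\begin{gathered}
\textit{Given $q\ge\max\{1,p-1\}$, does every $f\in L^{\frac q{p-1}}(\Omega;\R^{N\times n})$}\\
\textit{admit a solution $u\in W^{1,q}_0(\Omega;\R^N)$ of \eqref{sys}?}
\end{gathered}
\end{equation}
For $q<p$ such solutions are called \emph{very weak}. For the $p$-Laplacian the question goes back to Iwaniec \cite{Iw83}, who conjectured that the natural $L^q$ estimate holds for all $q>\max\{1,p-1\}$. Bul\'{\i}\v cek, Diening and Schwarzacher \cite{BDS} posed it for general operators. They answered it for $p=2$, $q>1$ and asymptotically linear $A$, and named the a~priori estimate as the missing ingredient for $p\neq2$.

We recall the positive results first. For $A=S$ and $q\ge p$ the answer is affirmative, see \cite{Iw83,DM} and, up to the boundary, \cite{BBKOS}. Below $p$, the published theory for $p\ne2$ covers a small interval $(p-\eps,p)$. There, estimates and regularity are due to Iwaniec and Sbordone \cite{IS} and Lewis \cite{Le}, and existence for general monotone systems is due to Bul\'{\i}\v cek and Schwarzacher \cite{BS}. See \cite{AM,SS} for extensions and \cite{BBS,MiS} for fluids. If $\dv f$ is a measure, solutions are known for scalar equations \cite{BG} and for the $p$-Laplace system \cite{DHM}, but this covers only special $f$.

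The negative results concern the lower end of the range. Colombo and Tione \cite{CT} constructed very weak $p$-harmonic functions of infinite energy in $W^{1,q}$, for $q$ slightly above $\max\{1,p-1\}$; see also \cite{KMSX}. Schikorra \cite{Sch} then showed that for such $q$ the a~priori estimate fails even for Lipschitz solutions, which disproves Iwaniec's conjecture. For related results with $p=2$ see \cite{SV}.

These counterexamples close the route proposed in \cite{BDS} for small $q$. However, none of them exhibits a datum without a solution, so they do not decide \eqref{Q}. We show that the mechanism behind them in fact \emph{produces} solutions. It does so up to exactly the exponent at which a~priori estimates take over, and existence fails only at the junction.

\section{Results}

From now on $p\ne2$. We define
\begin{equation}\label{qstar}
q_*=q_*(p):=\max_{s>0}\Big(\frac1{1+s}+\frac{(p-1)s^{p-1}}{1+s^{p-1}}\Big).
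\end{equation}
The expression in brackets is the integrability exponent of the laminates of \cite{CT}. We have $\max\{1,p-1\}<q_*<p$; for instance $q_*(3)\approx2.09$. Our main result is the following.

\begin{theorem}\label{T1}
Let $\Omega$ be a bounded $C^1$-domain, $A=S$ and $\max\{1,p-1\}\le q<p$.
\begin{itemize}
\item[(a)] If $q\ne q_*$, then for every $f\in L^{\frac q{p-1}}(\Omega;\R^{N\times n})$ there is a solution $u\in W^{1,q}_0(\Omega;\R^N)$ of \eqref{sys} with
\begin{equation}\label{est}
\int_\Omega|\nabla u|^q\dx\le C\int_\Omega|f|^{\frac q{p-1}}\dx,
\end{equation}
where $C$ does not depend on $f$.
\item[(b)] If $q=q_*$, then for all $f$ in a residual subset of $L^{\frac q{p-1}}(\Omega;\R^{N\times n})$ there is no ball $B\subset\Omega$ on which $\dv S(\nabla u)=\dv f$ has a solution $u\in W^{1,q}(B;\R^N)$.
\end{itemize}
\end{theorem}

We make three comments. First, in view of the classical range $q\ge p$, the number $q_*$ is the only exponent at which \eqref{Q} fails for the $p$-Laplace system. For $p>2$ the theorem includes all $f\in L^1$, which is false for the Laplacian.

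Second, (a) does not contradict \cite{Sch}. Below $q_*$ the estimate \eqref{est} holds for \emph{some} solution, which need not be the energy solution even if $f$ is bounded.

Third, (b) excludes all solutions, whatever their boundary values and however they are constructed. The same data do admit solutions in $W^{1,q}_0$ for every $q<q_*$.

Below $q_*$ much less structure is needed. We treat three settings at once, each given by a space of matrices $\M$, an operator $\D$ and a class of admissible maps:
\begin{itemize}
\item[(I)] $\M=\R^{N\times n}$, $\D u=\nabla u$, and all maps are admissible;
\item[(II)] $N=n$, $\M$ consists of the symmetric matrices, $\D u=\frac12(\nabla u+\nabla u^T)$, and all maps are admissible;
\item[(III)] $N=n$, $\M$ consists of the trace-free symmetric matrices, $\D$ is as in (II), and the solenoidal maps are admissible.
\end{itemize}
We put $\Cc(u):=0$. In (III) we also allow the convective term $\Cc(u):=u\otimes u-\frac1n|u|^2I$. The problem is
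\begin{equation}\label{gen}
\int_\Omega\big(a(x)S(\D u)-\Cc(u)\big)\cdot\D\varphi\dx=\int_\Omega f\cdot\D\varphi\dx
\quad\text{for all admissible }\varphi\in C_c^\infty(\Omega;\R^N).
\end{equation}
In (III) this is the steady Stokes or Navier--Stokes system of a power-law fluid.

\begin{theorem}\label{T2}
Let $\Omega$ be any bounded domain and let $a$ be measurable with $c_1\le a\le c_2$. Let $\max\{1,p-1\}\le q<q_*$, with $q>1$ in {\rm(II)} and {\rm(III)}. Then for every $f\in L^{\frac q{p-1}}(\Omega;\M)$, every admissible $u_0\in C_c^\infty(\Omega;\R^N)$ and every $\eps>0$ there is an admissible solution $u\in W^{1,q}_0(\Omega;\R^N)$ of \eqref{gen} with $\|u-u_0\|_\infty\le\eps$. If $u_0=0$, then $u$ satisfies \eqref{est}.
\end{theorem}

In particular, power-law fluids can be driven by arbitrary measures.

\begin{corollary}\label{C1}
In setting {\rm(III)}, let $p>2-\frac1n$ and $\max\{1,p-1\}<q<\min\{q_*,\frac{n(p-1)}{n-1}\}$. Then for every finite $\R^n$-valued Radon measure $\mu$ on $\Omega$, the problem \eqref{gen} with right hand side $\int_\Omega\varphi\cdot{\rm d}\mu$ has a bounded solenoidal solution in $W^{1,q}_0(\Omega;\R^n)$.
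\end{corollary}

For scalar equations no structure is needed at all, not even monotonicity.

\begin{theorem}\label{T3}
Let $N=1$, let $\Omega$ be any bounded domain and let $A$ satisfy \eqref{coer}--\eqref{grow}. There is $q_0=q_0(p,c_1,c_2)>\max\{1,p-1\}$ with the following property. If $\max\{1,p-1\}\le q<q_0$, then every $f\in L^{\frac q{p-1}}(\Omega;\R^n)$ admits a solution $u\in W^{1,q}_0(\Omega)$ of \eqref{sys} with
\[
\int_\Omega|\nabla u|^q\dx\le C\int_\Omega\big(1+|f|^{\frac q{p-1}}\big)\dx .
\]
\end{theorem}

The part $q\ge q_*$ of Theorem~\ref{T1} rests on one inequality, which takes over the roles played in \cite{BDS} by the weighted estimates and by the div--curl lemma. For $z=(\xi,\sigma)\in\M\times\M$ we write
\[
[z]:=|\xi|+|\sigma|^{\frac1{p-1}},\qquad \E(z):=|\sigma-S(\xi)|,\qquad \K:=\{z:\E(z)=0\}.
\]
Let $\T=\R^n/\mathbb Z^n$, and let a bar denote the mean value over $\T$. A \emph{periodic pair} is an integrable map $z=(\xi,\sigma):\T\to\R^{N\times n}\times\R^{N\times n}$ such that $\xi-\bar\xi$ is a gradient and $\dv\sigma=0$.

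\begin{theorem}[one-sided div--curl inequality]\label{T4}
There is $C=C(p)$ such that for every periodic pair $z$ with $[z]\in L^{q_*}(\T)$ and every $T>[\bar z]$
\begin{equation}\label{key}
\int_{\{[z]<T\}}|\xi|^p\dx\le\bar\xi\cdot\bar\sigma+C\int_\T\E(z)\,[z]\,\min\Big\{1,\Big(\frac T{[z]}\Big)^{p-q_*}\Big\}\dx .
\end{equation}
\end{theorem}

Several ideas in the proofs come from earlier work. Staircase laminates are due to Faraco \cite{Fa}, and the one we use is that of \cite{CT}. The iteration is a form of convex integration as in \cite{MS,AFS,KMSX}; for power-law fluids see also \cite{BMS}. The obstacle problem is a vector-valued partial balayage \cite{GS}. To our knowledge, its use in place of the Calder\'on--Zygmund decomposition is due to Ouyang, Spector and Stockdale \cite{OSS}. The integrands that we attach to it are relatives of the functions of Burkholder and \v Sver\'ak \cite{Bu,BM}. Baire category is combined with scaling in the spirit of \cite{GKL}.

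\begin{remark}
The solutions in Theorem~\ref{T2} are far from unique, and we do not claim that they arise from any natural approximation. We do not address uniqueness for $q_*\le q<p$. In the settings {\rm(II)} and {\rm(III)} we prove nothing for $q\ge q_*$.
\end{remark}

To summarize, the paper provides:
\begin{itemize}
\item[1)] existence for the $p$-Laplace system in the range where a~priori estimates fail, and non-existence at one exponent, which completes the answer to \eqref{Q} (Theorem~\ref{T1});
\item[2)] existence far from the duality exponent for rough coefficients, power-law fluids and general scalar operators (Theorems~\ref{T2} and~\ref{T3}, Corollary~\ref{C1}).
\end{itemize}

Section~\ref{S:aux} collects the tools. Theorem~\ref{T1} is proved in Section~\ref{S:T1}, using Theorems~\ref{T2} and~\ref{T4}. These and Theorem~\ref{T3} are proved in Sections~\ref{S:T2} and~\ref{S:T4}, and the corollary in Section~\ref{S:C}.

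\section{Auxiliary tools}\label{S:aux}

Throughout, $P:=p-1$ and $r:=q/P$, so that $[z]^q$ is comparable to $|\xi|^q+|\sigma|^r$. The \emph{dilations} $(\xi,\sigma)\mapsto(\lambda\xi,\lambda^P\sigma)$, $\lambda>0$, preserve $\K$. We write $Q:=(-\frac12,\frac12)^n$.

\subsection{The exponent $q_*$}
Let $\gamma(s)$ be the bracket in \eqref{qstar}. Then $\gamma<p$, $\gamma(0)=1$ and $\gamma(\infty)=P$. If $P>1$, then $\gamma(s)-P=\frac1{1+s}-\frac P{1+s^P}$ is positive for large $s$. The substitution $s\mapsto s^{-P}$ gives
\begin{equation}\label{dual}
q_*(p')=q_*(p)/P,
\end{equation}
which reduces the case $P<1$ to $P>1$. Hence the maximum is attained and $\max\{1,P\}<q_*<p$.

We fix a maximizer $s$ and put $k:=s^{(P-1)/2}$ and $\omega:=ks$. Thus $s^P=k\omega$ and $s^p=\omega^2$. The condition $\gamma'(s)=0$ reads $1+k\omega=P(k+\omega)$. It gives
\begin{equation}\label{ids}
p=\frac{(1+k)(1+\omega)}{k+\omega},\qquad p-2=\frac{(k-1)(\omega-1)}{k+\omega},\qquad p-q_*=\frac{1+\omega}{k+\omega}=\frac{q_*}k .
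\end{equation}
Since $p-q_*<1$, we have $k>1$. We set
\[
b:=\frac{1+\omega}{k-1},\qquad R:=k(1+\omega),\qquad c_*:=bR-\omega>0,\qquad L(z):=b|k\xi-\sigma|-\xi\cdot\sigma-\omega .
\]

\begin{lemma}\label{L:alg}
We have $L\le0$ on $\K$, and
\begin{equation}\label{cid}
q_*c_*=\frac{(p-q_*)R^2}{4k}+\frac{p\,bR}2+\frac{kb^2(p-2)^2}{4(p-q_*)} .
\end{equation}
\end{lemma}

\begin{proof}
The first claim says that $h(t):=b(kt-|t|^{P-1}t)-|t|^p\le\omega$ for all $t\in\R$. We have $h(1)=h(-s)=\omega$. Since $k-P=\frac{k^2-1}{k+\omega}$ and $Pk-1=\frac{\omega(k^2-1)}{k+\omega}$, also
\[
h'(1)=b(k-P)-p=0,\qquad h'(-s)=k\big(p\omega-b(Pk-1)\big)=0 .
\]
On each half-line $h'$ is a combination of three distinct powers of $|t|$, so it has at most two zeros there, counted with multiplicity. Moreover, $h(0)=0$ and $h(\pm\infty)=-\infty$. Suppose that the maximum on a half-line exceeded $\omega$. Then the maximum point would be the second zero, and $h'$ would not change sign at $1$, respectively $-s$. That zero would be multiple, which is impossible.

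For \eqref{cid} let $\delta:=p-q_*$. By \eqref{ids}, $q_*=k\delta$, $p=(k+1)\delta$ and $b(p-2)=\delta(\omega-1)$. Hence
\[
q_*c_*-\tfrac12p\,bR=\tfrac12\delta(k-1)bR-k\delta\omega=\tfrac12k\delta(1+\omega^2).
\]
The two remaining terms add up to $\frac14k\delta\big((1+\omega)^2+(\omega-1)^2\big)$, which is the same number.
\end{proof}

\subsection{Laminates}
In any of the settings (I)--(III), a \emph{test pair} on an open set is a map $w=(\D v,\tau)$ with the following properties: $v$ and $\tau$ are smooth and compactly supported, $v$ is admissible, $\tau$ takes values in $\M$, and $\int\tau\cdot\D\varphi\dx=0$ for all admissible $\varphi\in C^\infty_c$.

We call $\zeta\in\M\times\M$ a \emph{wave direction} if there are a unit vector $e$ and a linear map $\mathcal B$ such that $\mathcal B(e\otimes e)=\zeta$ and $\mathcal B(\nabla^2\psi)$ is a test pair for all $\psi\in C_c^\infty(\R^n)$. A matrix $m\in\M$ with $|m|=1$ is \emph{good} if both $(m,0)$ and $(0,m)$ are wave directions.

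The good matrices span $\M$. To see this, let $e_1,\dots,e_n$ be any orthonormal basis, write $\partial_i$ for the derivative along $e_i$, and consider the divergence-free symmetric fields
\[
\mathcal T_{ij}\psi:=\partial_j^2\psi\,e_i\otimes e_i-\partial_i\partial_j\psi\,(e_i\otimes e_j+e_j\otimes e_i)+\partial_i^2\psi\,e_j\otimes e_j .
\]
The following matrices are good after normalization.
\begin{itemize}
\item[(I)] $y\otimes e_1$ with $y\in\R^N\setminus\{0\}$. Use $v=\partial_1\psi\,y$ and $\tau=y\otimes(\partial_2^2\psi\,e_1-\partial_1\partial_2\psi\,e_2)$.
\item[(II)] $e_1\otimes e_1$. Use $v=\partial_1\psi\,e_1$ and $\tau=\mathcal T_{12}\psi$.
\item[(III)] $e_1\otimes e_1-e_2\otimes e_2$. Use $v=\partial_2\psi\,e_1-\partial_1\psi\,e_2$ with $e=(e_1+e_2)/\sqrt2$. For $\tau$ take the trace-free part of $\mathcal T_{12}\psi$ if $n=2$, and of $\mathcal T_{13}\psi-\mathcal T_{23}\psi$ if $n\ge3$.
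\end{itemize}

A \emph{laminate} is a probability measure obtained from a Dirac mass by finitely many splittings. A splitting replaces an atom by two atoms with the same total mass and barycenter, on a line of direction $(m,0)$ or $(0,m)$ with $m$ good. Translations, dilations and the map $z\mapsto-z$ send laminates to laminates.

\begin{lemma}\label{L:real}
For every laminate $\nu$ with barycenter $z$ there are uniformly bounded test pairs $w_j$ on $Q$ such that $\int_QH(z+w_j)\dx\to\int H\dd\nu$ for all continuous $H$.
\end{lemma}

\begin{proof}
This is standard, cf.\ \cite{MS}. Consider a splitting of $z$ into $z+(1-t)\zeta$ and $z-t\zeta$. Take a smooth $1$-periodic function $g$ with $-t\le g''\le1-t$, such that $g''$ equals $1-t$ and $-t$ on intervals of length almost $t$ and $1-t$. Put $\psi=j^{-2}\chi(x)g(jx\cdot e)$, where $\chi\in C^\infty_c(Q;[0,1])$ equals $1$ on most of $Q$. Then $\mathcal B(\nabla^2\psi)=\chi g''\zeta+O(1/j)$, and $z+\mathcal B(\nabla^2\psi)$ equals the two new atoms on open sets of almost the right measure. Fill most of these sets with finitely many cubes and repeat for the next splitting.
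\end{proof}

\begin{lemma}\label{L:stair}
Let $m$ be good.
\begin{itemize}
\item[(a)] Let $0<q<q_*$. There is $C=C(p,q)$ such that for every $\delta>0$ there is a laminate $\nu$ with barycenter $(0,m)$, supported in $\{[w]\ge1/C\}$, with
\[
\int[w]^q\dd\nu\le C,\qquad\int_{\{w\notin\K\}}[w]^q\dd\nu\le\delta .
\]
\item[(b)] Let $q=q_*$. There are laminates $\nu_J$ with barycenter $0$ such that $\int\E^r\dd\nu_J$ is bounded and $\int|\xi|^q\dd\nu_J\to\infty$ as $J\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $(\alpha m,\beta m)$ with $(\alpha,\beta)\in\R^2$, and put $Z_t:=(t,-s^Pt^P)$. The point $(0,-s^P)$ splits into $(-s,-s^P)\in\K$ and $Z_1$.

Let $\theta\in(1,2]$. The point $Z_t$ splits horizontally into $(-st,-s^Pt^P)\in\K$, with weight $\frac{\theta-1}{\theta+s}$, and $(\theta t,-s^Pt^P)$. The latter splits vertically into $(\theta t,\theta^Pt^P)\in\K$ and $Z_{\theta t}$. The fraction of the mass of $Z_t$ that reaches $Z_{\theta t}$ is
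\[
\pi(\theta)=\frac{1+s}{\theta+s}\cdot\frac{\theta^P+s^P}{\theta^P(1+s^P)}=\theta^{-q_*}\big(1+O((\theta-1)^2)\big),
\]
because $\pi(1)=1$ and $\pi'(1)=-\gamma(s)=-q_*$. We perform $J$ such steps, starting from $Z_1$. The atoms created in step $j+1$ have size comparable to $\theta^j$ and mass at most $\pi^j$. The only final atom outside $\K$ is $Z_{\theta^J}$, and its mass is at most $\pi^J$.

For (a), fix $\theta$ with $\pi\theta^q<1$, take $J$ large, and apply a dilation and $z\mapsto-z$.

For (b), take $\theta=1+J^{-2/3}$. Then $(\pi\theta^q)^j\to1$ uniformly in $j\le J$. Hence $\int\E^r\dd\nu$ is bounded. The atoms $(-st,-s^Pt^P)$ contribute at least a constant times $J(\theta-1)=J^{1/3}$ to $\int|\xi|^q\dd\nu$. Finally, split $0$ into $(0,\pm s^P)$ and use this laminate and its reflection.
\end{proof}

\subsection{An obstacle problem}

\begin{lemma}\label{L:obst}
Let $F\in L^2(\T;\R^{N\times n})$ with $|\bar F|<1$. There are $v\in W^{2,2}(\T;\R^{N\times n})$ and a measurable set $E\subset\T$ such that, almost everywhere,
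\[
|F+\Delta v|\le1\text{ in }\T,\qquad|F+\Delta v|=1\text{ in }E,\qquad\nabla^2v=0\text{ in }\T\setminus E .
\]
Moreover, $\int_E(|F|-1)\dx\ge0$.
\end{lemma}

\begin{proof}
The convex functional $\int_\T\frac12|\nabla v|^2+|v|-F\cdot v\dx$ is bounded below by
\[
\tfrac12\|\nabla v\|_2^2+(1-|\bar F|)|\bar v|-C\|F\|_2\|\nabla v\|_2 .
\]
So it has a minimizer $v\in W^{1,2}$. Put $E:=\{v\ne0\}$. The Euler--Lagrange equation is $-\Delta v+g=F$, where $|g|\le1$, and $g=v/|v|$ in $E$. Thus $v\in W^{2,2}$, and $\nabla^2v$ vanishes almost everywhere on $\{v=0\}$.

Test the equation with $\beta_\eps(v):=v/\sqrt{\eps^2+|v|^2}$. Since $\beta_\eps$ is monotone, $\nabla v\cdot\nabla\beta_\eps(v)\ge0$, so $\int g\cdot\beta_\eps(v)\dx\le\int_E|F|\dx$. The left hand side tends to $|E|$ as $\eps\to0$.
\end{proof}

\subsection{Cutting off divergence-free fields}
Let $\eta\in C_c^\infty(Q)$ and $1<t<\infty$, and let $\sigma\in L^t$ be divergence-free near the support of $\eta$. With $\Delta^{-1}$ taken on $\T$, we put
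\[
\Rc_\eta\sigma:=\int_Q\eta\sigma\dx+\nabla\Delta^{-1}(\sigma\nabla\eta).
\]
Then $\eta\sigma-\Rc_\eta\sigma$ is divergence-free on $\T$ and has mean zero. By the linear Calder\'on--Zygmund estimate,
\begin{equation}\label{Rest}
\|\Rc_\eta\sigma\|_{W^{1,t}(\T)}\le C(\eta,t)\|\sigma\|_{L^t(\operatorname{supp}\eta)} .
\end{equation}

\section{Proof of Theorem~\ref{T1}}\label{S:T1}

For $q<q_*$, part (a) is the case $a\equiv1$, $u_0=0$ of Theorem~\ref{T2} in setting (I). It remains to treat $q\ge q_*$. We first prove compactness, then uniform estimates and existence for $q>q_*$, and finally non-existence.

\subsection{Compactness}

\begin{lemma}\label{L:comp}
Let $q=q_*$ and let $U$ be a bounded open set. Let $\nabla u_i\rightharpoonup\nabla u$ in $L^q(U)$ and $f_i\to f$ in $L^r(U)$, and assume that $\dv S(\nabla u_i)=\dv f_i$ in $U$. Then $\nabla u_i\to\nabla u$ in measure, and $\dv S(\nabla u)=\dv f$ in $U$.
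\end{lemma}

\begin{proof}
After passing to a subsequence, $\nabla u_i$ generates a Young measure $(\nu_x)$, and $|\nabla u_i|^q\dx$ converges weakly$^*$ to a finite measure $\mathfrak m$. It suffices to show that $\nu_x$ is a Dirac mass for almost every $x$. Indeed, this gives convergence in measure, and then $S(\nabla u_i)\to S(\nabla u)$ in $L^1$ because $r>1$.

Almost every $x_0$ is an $L^r$-Lebesgue point of $f$ and a Lebesgue point of $x\mapsto\int H\dd\nu_x$ for all $H\in C_0(\R^{N\times n})$, and the blow-ups of $\mathfrak m$ at $x_0$ converge to a multiple of Lebesgue measure. Fix such a point and put
\[
\nu:=\nu_{x_0},\qquad\xi_0:=\int\xi\dd\nu,\qquad\sigma_0:=\int S(\xi)\dd\nu .
\]
A diagonal argument gives $\rho_j\to0$ and $i_j\to\infty$ such that the maps
\[
v_j(y):=\rho_j^{-1}u_{i_j}(x_0+\rho_jy)+\text{const},\qquad g_j(y):=f_{i_j}(x_0+\rho_jy)-f(x_0)
\]
have the following properties on $Q$. The gradients $\nabla v_j$ generate the homogeneous Young measure $\nu$. We have $g_j\to0$ in $L^r$. For every concentric cube $Q'\Subset Q$,
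\[
\limsup_j\int_{Q\setminus Q'}|\nabla v_j|^q\dd y\le C|Q\setminus Q'| .
\]
The sequence $\nabla v_j$ is bounded in $L^q$ and $q>\max\{1,P\}$. Hence, for a suitable choice of the constants, $v_j-\xi_0y\to0$ in $L^q$. The divergence-free fields $\sigma_j:=S(\nabla v_j)-g_j$ converge weakly to $\sigma_0$ in $L^r$.

Take $\eta\in C_c^\infty(Q;[0,1])$ with $\eta=1$ on $Q'$, and define the periodic pairs
\[
z_j:=\Big(\xi_0+\nabla\big(\eta(v_j-\xi_0y)\big),\ \sigma_0+\eta(\sigma_j-\sigma_0)-\Rc_\eta(\sigma_j-\sigma_0)\Big).
\]
Their mean is $(\xi_0,\sigma_0)$. By \eqref{Rest} and the compact embedding, $\Rc_\eta(\sigma_j-\sigma_0)\to0$ in $L^r$. So on $Q'$ the first component of $z_j$ is $\nabla v_j$, and $\E(z_j)\to0$ in $L^r(Q')$. Moreover, $\limsup_j\int_{Q\setminus Q'}[z_j]^q\dd y\le C|Q\setminus Q'|$.

The last integrand in \eqref{key} is at most $T^{p-q}\E(z)[z]^{q-P}\le CT^{p-q}[z]^q$. We use the first bound and H\"older's inequality on $Q'$, and the second bound on $Q\setminus Q'$. Since $[z]=2|\xi|$ on $\K$, Theorem~\ref{T4} gives for large $T$
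\[
|Q'|\int_{\{2|\xi|<T\}}|\xi|^p\dd\nu\le\xi_0\cdot\sigma_0+CT^{p-q}|Q\setminus Q'| .
\]
Let $Q'\nearrow Q$ and then $T\to\infty$. We obtain $\int S(\xi)\cdot\xi\dd\nu\le\xi_0\cdot\sigma_0$, that is,
\[
\int\big(S(\xi)-S(\xi_0)\big)\cdot(\xi-\xi_0)\dd\nu\le0 .
\]
By strict monotonicity, $\nu=\delta_{\xi_0}$.
\end{proof}

\subsection{Uniform estimates}
Let $q_*<q<p$. We show that every solution $u\in W^{1,q}_0(\Omega;\R^N)$ of \eqref{sys} satisfies \eqref{est}.

\smallskip
\emph{Step 1: the torus.} We claim that there is $\eps_0>0$ with the following property. If $z$ is a periodic pair with $\bar z=0$ and $[z]\in L^q$, and if $\E(z)\le\eps_0[z]^P+h^P$ with $h\ge0$, then
\begin{equation}\label{torus}
\|[z]\|_{L^t(\T)}\le C\|h\|_{L^t(\T)}\qquad\text{for all }t\in[q,p].
\end{equation}
For $\Lambda>0$ let $\phi_\Lambda(\rho):=\rho^p\max\{\rho,\Lambda\}^{q-p}$. Multiply \eqref{key} by $T^{q-p-1}$ and integrate over $T>\Lambda$. Since $q_*<q<p$, this gives
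\[
\int_\T|\xi|^p\max\{[z],\Lambda\}^{q-p}\dx\le C\int_\T\E(z)[z]\max\{[z],\Lambda\}^{q-p}\dx .
\]
As $[z]^p\le C|\xi|^p+C\E(z)[z]$, it follows that
\[
\int_\T\phi_\Lambda([z])\dx\le C_1\int_\T\frac{\E(z)}{[z]^P}\,\phi_\Lambda([z])\dx .
\]
The left hand side is finite. Put $\eps_0:=1/(4C_1)$. The part of the right hand side where $h^P\le\eps_0[z]^P$ can be absorbed. Elsewhere $[z]\le Ch$, and we always have $\E(z)\le2[z]^P$. Hence
\[
\int_\T\phi_\Lambda([z])\dx\le C\int_\T\phi_\Lambda(h)\dx .
\]
For $t=q$, let $\Lambda\to0$. For $t=p$, multiply by $\Lambda^{p-q}$ and let $\Lambda\to\infty$. For $q<t<p$, multiply by $\Lambda^{t-q-1}$ and integrate over $\Lambda>0$. This proves \eqref{torus}.

\smallskip
\emph{Step 2: localization.} Fix $\kappa>0$ so small that $q-\kappa>q_*$ and that, for all $t\in[q,p]$,
\[
W^{1,t-\kappa}\hookrightarrow L^t,\qquad W^{1,(t-\kappa)/P}\hookrightarrow L^{t/P}.
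\]
We claim that for $t\in[q,p]$
\begin{equation}\label{loc}
\|\nabla u\|_{L^t(\Omega)}\le C\|f\|_{L^{t/P}(\Omega)}^{1/P}+C\|\nabla u\|_{L^{t-\kappa}(\Omega)} .
\end{equation}
Put $\sigma:=S(\nabla u)-f$, which is divergence-free. Near a boundary point, after a rigid motion, $\Omega$ is the image of a half-ball under $\Psi(y)=(y',y_n+g(y'))$, where $|\nabla g|$ is as small as we wish. Let $J:=\nabla\Psi$, so that $\det J=1$. On the half-ball define
\[
\hat u:=u\circ\Psi,\qquad\hat\sigma:=(\sigma\circ\Psi)J^{-T},\qquad\hat f:=f\circ\Psi .
\]
Then $\dv\hat\sigma=0$. Let $O$ be the reflection in $\{y_n=0\}$. We extend these maps to the full ball $B\Subset Q$ by
\[
\hat u(y):=-\hat u(Oy),\qquad\hat\sigma(y):=-\hat\sigma(Oy)O,\qquad\hat f(y):=\hat f(Oy).
\]
Then $\hat u\in W^{1,q}(B)$. Also $\dv\hat\sigma=0$ in $B$, because $\varphi-\varphi\circ O$ vanishes on $\{y_n=0\}$ for every test function $\varphi$. Since $S$ is homogeneous and commutes with $\xi\mapsto-\xi O$,
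\[
|\hat\sigma-S(\nabla\hat u)|\le\eps|\nabla\hat u|^P+2|\hat f|\quad\text{in }B,
\]
where $\eps$ is small if $B$ is small. Near an interior point the same holds without any change of variables.

Choose $\eta\in C_c^\infty(B;[0,1])$ such that $\eta=1$ on $\frac12B$ and $\eta^P$ is smooth. Then
\[
z:=\big(\nabla(\eta\hat u),\ \eta^P\hat\sigma-\Rc_{\eta^P}\hat\sigma\big)
\]
is a periodic pair with mean zero. We have $|S(\xi+\zeta)-S(\xi)|\le\eps|\xi|^P+C_\eps|\zeta|^P$. So for small $\eps$ the hypothesis of Step 1 holds with
\[
h^P:=C\big(|\hat f|+|\hat u|^P\big)\chi_B+|\Rc_{\eta^P}\hat\sigma| .
\]
By \eqref{Rest} and the choice of $\kappa$, the norm $\|h\|_t$ is bounded by the right hand side of \eqref{loc}. Now \eqref{torus} and a finite covering of $\overline\Omega$ give \eqref{loc}.

\smallskip
\emph{Step 3: the lower order term.} If $f=0$, finitely many applications of \eqref{loc} give $u\in W^{1,p}_0$, and therefore $u=0$.

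Suppose that \eqref{est} fails. By homogeneity there are solutions $u_i\in W^{1,q}_0$ with $\|\nabla u_i\|_q=1$ and with data $f_i\to0$ in $L^r$. By Lemma~\ref{L:comp}, a subsequence of $\nabla u_i$ converges in measure to the gradient of a solution in $W^{1,q}_0$ with datum $0$, hence to $0$. So $\nabla u_i\to0$ in $L^{q-\kappa}$. This contradicts \eqref{loc} with $t=q$.

\subsection{Existence for $q>q_*$}
Let $f_i:=f\chi_{\{|f|\le i\}}$, and let $u_i\in W^{1,p}_0$ be the energy solution with datum $f_i$. By the previous subsection, $u_i$ satisfies \eqref{est}. A subsequence converges weakly in $W^{1,q}_0$, and the limit satisfies \eqref{est}. By Lemma~\ref{L:comp} it solves \eqref{sys}. This completes the proof of (a).

\subsection{Non-existence for $q=q_*$}
For a ball $B\subset\Omega$ and $M\in\mathbb N$, let $X_{B,M}$ be the set of all $f\in L^r(\Omega;\R^{N\times n})$ for which the system has a solution on $B$ with $\|\nabla u\|_{L^q(B)}\le M$. This set is closed by Lemma~\ref{L:comp}. We show that it has no interior point. Part (b) then follows by taking the union over all $M$ and all balls with rational center and radius.

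Suppose that $X_{B,M}$ contains the open ball of radius $\eps$ around $f_0$. We may assume that $B$ is centered at $0$. By Lemmas~\ref{L:real} and~\ref{L:stair}(b), there are test pairs $(\nabla v,\tau)$ for which $\int|\nabla v|^q\dx$ is arbitrarily large compared with $\int|S(\nabla v)-\tau|^r\dx$. We dilate such a pair and put $g:=S(\nabla v)-\tau$. This yields $v\in C_c^\infty$ and a bounded, compactly supported $g$ with
\begin{equation}\label{bad}
\dv S(\nabla v)=\dv g,\qquad\|g\|_{L^r(\R^n)}<\eps,\qquad\|\nabla v\|_{L^q(\R^n)}>M .
\end{equation}
For small $\rho$ the datum $f_0+\rho^{-n/r}g(\cdot/\rho)$ lies in $X_{B,M}$. Let $u_\rho$ be a corresponding solution, and put $U_\rho(y):=\rho^{n/q-1}u_\rho(\rho y)$. Then $\|\nabla U_\rho\|_{L^q(B/\rho)}\le M$, and $U_\rho$ solves the system on $B/\rho$ with datum $g+\rho^{n/r}f_0(\rho\,\cdot)$. As $\rho\to0$, this datum tends to $g$ in $L^r_{\rm loc}(\R^n)$. By Lemma~\ref{L:comp} and a diagonal argument we obtain a map $U$ with
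\[
\dv S(\nabla U)=\dv g\quad\text{in }\R^n,\qquad\|\nabla U\|_{L^q(\R^n)}\le M .
\]

Let $z:=(\nabla U,S(\nabla U)-g)$. Since $q,r\in(1,\infty)$, it is the limit in $L^q(\R^n)\times L^r(\R^n)$ of test pairs, see \cite[Chapters~II and~III]{Ga}. After a rescaling of $x$, each test pair is a periodic pair with mean zero. By Fatou's lemma on the left and dominated convergence on the right, \eqref{key} therefore holds for $z$ on $\R^n$, without the term $\bar\xi\cdot\bar\sigma$. As $\E(z)=|g|$, we get
\[
\int_{\{[z]<T\}}|\nabla U|^p\dx\le C\int_{\R^n}|g|\,[z]\dx<\infty\qquad\text{for all }T>0 .
\]
Thus $\nabla U\in L^p(\R^n)$, and by density we may test the equations for $U$ and $v$ with $U-v$. Strict monotonicity gives $\nabla U=\nabla v$, contrary to \eqref{bad}. \qed

\section{Proof of Theorems~\ref{T2} and~\ref{T3}}\label{S:T2}

In both theorems we have to find a map with values in the graph of the nonlinearity. We measure the distance from the graph by a \emph{defect function}. By this we mean a Carath\'eodory function $d:\Omega\times\M^2\to[0,\infty)$ with $d(x,z)\le C(1+[z]^q)$, for which there is $\kappa>0$ such that the following holds. For almost every $x$ and every $z$ there is a laminate $\nu$ with barycenter $z$ and
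\begin{equation}\label{defect}
\int2d(x,w)+\kappa[w-z]^q\dd\nu(w)\le d(x,z).
\end{equation}

\subsection{Reducing the defect}

\begin{proposition}\label{P:step}
Let $d$ be a defect function, let $z:\Omega\to\M^2$ be measurable with $[z]\in L^q(\Omega)$, and let $\delta>0$. There is a test pair $w=(\D v,\tau)$ on $\Omega$ with $\|v\|_\infty\le\delta$ and
\[
\int_\Omega2d(x,z+w)+\kappa[w]^q\dx\le\int_\Omega d(x,z)\dx+\delta .
\]
\end{proposition}

\begin{proof}
Put $H(x,w):=2d(x,z(x)+w)+\kappa[w]^q$ and $\delta':=\delta/(1+|\Omega|)$. Almost every $x_0$ is a Lebesgue point of $d(\cdot,z)$ and of each of the maps $x\mapsto H(x,\cdot)\in C(\{|w|\le i\})$, $i\in\mathbb N$. At such a point, \eqref{defect} and Lemma~\ref{L:real} give a test pair $w$ on $Q$ with
\[
\int_QH(x_0,w(y))\dd y<d(x_0,z(x_0))+\delta' .
\]
So on every sufficiently small cube $Q'$ centered at $x_0$, the rescaled copy $w'=(\D v',\tau')$ of $w$ satisfies
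\[
\int_{Q'}H(x,w')\dx\le\int_{Q'}d(x,z)+\delta'\dx,\qquad\|v'\|_\infty\le\delta .
\]
By Vitali's theorem, finitely many disjoint such cubes cover $\Omega$ up to a set over which the integral of $H(x,0)$ is below $\delta'$. The sum of the corresponding test pairs has the required properties.
\end{proof}

\subsection{A defect function for Theorem~\ref{T2}}
It suffices to find a continuous function $d_0\ge0$ that satisfies \eqref{defect}, vanishes exactly on $\K$, and is homogeneous of degree $q$ under dilations. Indeed, $d(x,\xi,\sigma):=d_0(\xi,\sigma/a(x))$ is then a defect function that vanishes exactly when $\sigma=a(x)S(\xi)$.

Exchanging $\xi$ and $\sigma$ maps laminates to laminates and replaces $(p,q)$ by $(p',q/P)$. By \eqref{dual}, it preserves the condition $\max\{1,p-1\}\le q<q_*$. So we may assume $p>2$. We take
\[
d_0(z):=\E(z)\,[z]^{q-P}.
\]
By homogeneity let $[z]=1$, so that $d_0(z)=\E:=\E(z)\le2$. Fix a basis of $\M$ consisting of good matrices $m_i$. After changing their signs,
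\[
\sigma-S(\xi)=\sum_i\alpha_im_i\qquad\text{with }0\le\alpha_i\le C\E .
\]
Let $\lambda$ be large. For each $i$ in turn we split along $(0,m_i)$. The coefficient $\alpha_i$ jumps to $\lambda^P$ with probability $\alpha_i\lambda^{-P}$, and otherwise it becomes $0$. There are three kinds of outcomes.

\emph{No jump.} We arrive at $z_0:=(\xi,S(\xi))\in\K$, and $[z_0-z]^q=\E^r\le C\E$ because $r\ge1$.

\emph{At least two jumps.} This has probability at most $C\E\lambda^{-2P}$. It contributes at most $C\E\lambda^{q-2P}$ to $\int d_0\dd\nu$.

\emph{Exactly one jump.} This has probability at most $C\E\lambda^{-P}$, and we arrive at $z_0+(0,\lambda^Pm_i)$. We split this point further by the laminate of Lemma~\ref{L:stair}(a) with $\delta=1/\lambda$, dilated by $\lambda$ and translated by $z_0$. Its atoms are of the form $z_0+w$ with $[w]\ge\lambda/C\ge1$. If $w\in\K$, then $\E(z_0+w)\le C[w]^{p-2}$, because $p>2$. Hence
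\[
d_0(z_0+w)\le C[w]^{q-1}\le C[w]^q/\lambda .
\]
If $w\notin\K$, we use $d_0(z_0+w)\le C[w]^q$. So the integral of $d_0$ over this laminate is at most $C\lambda^{q-1}$, and the integral of $[\,\cdot-z]^q$ is at most $C\lambda^q$.

Since $2P>p$, the resulting laminate satisfies
\[
\int d_0\dd\nu\le C\lambda^{q-p}\E,\qquad\int[w-z]^q\dd\nu(w)\le C(\lambda)\,\E .
\]
As $q<p$, we can fix $\lambda$ with $C\lambda^{q-p}\le\frac14$. Then \eqref{defect} holds with $\kappa=1/(2C(\lambda))$.

\subsection{A defect function for Theorem~\ref{T3}}
We are in setting (I) with $N=1$, so every unit vector is good. Fix $x$, and let $\K_x$ be the graph of $A(x,\cdot)$. This map is onto, by \eqref{coer} and Brouwer's theorem. Hence there is $C_0=C_0(p,c_1,c_2)$ with the following two properties:
\begin{itemize}
\item for each $\xi$ there is $\sigma$ with $(\xi,\sigma)\in\K_x$ and $|\sigma|\le C_0(1+|\xi|)^P$;
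\item for each $\sigma$ there is $\xi$ with $(\xi,\sigma)\in\K_x$ and $|\xi|\le C_0(1+|\sigma|)^{1/P}$.
\end{itemize}

We claim that there is $q_0>\max\{1,P\}$ such that, for $q<q_0$, every $z$ is the barycenter of laminates $\nu$ with
\begin{equation}\label{claim}
\int(1+[w])^q\dd\nu\le C(1+[z])^q\quad\text{and}\quad\int_{\{w\notin\K_x\}}(1+[w])^q\dd\nu\ \text{ arbitrarily small}.
\end{equation}
The two properties and the claim are symmetric in $\xi$ and $\sigma$, so we may assume $P>1$. Let $\eps\in(0,\frac12)$. We call $(\xi,\sigma)$ a \emph{seed of size} $\lambda\ge1/\eps$ if
\[
|\xi|\le2C_0\eps\lambda,\qquad|\sigma|\le\lambda^P .
\]
Given such a seed, choose $(\xi^*,\sigma)\in\K_x$ with $|\xi^*|\le2C_0\lambda$ and split $\xi=\eps\xi^*+(1-\eps)\xi'$. Then $|\xi'|\le8C_0\eps\lambda$. Next choose $(\xi',\sigma^*)\in\K_x$ with $|\sigma^*|\le C_1(\eps\lambda)^P$, where $C_1$ does not depend on $\eps$, and split $\sigma=(1-4^{-P})\sigma^*+4^{-P}\sigma'$. Then $(\xi',\sigma')$ is a seed of size $\theta\lambda$ and has weight $\pi$, where
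\[
\theta:=4(1+C_1\eps^P)^{1/P},\qquad\pi:=(1-\eps)4^{-P}.
\]
The other two atoms lie in $\K_x$ and satisfy $[w]\le C\lambda$. Since $P>1$, we can fix $\eps$ such that
\[
\pi\theta^P=(1-\eps)(1+C_1\eps^P)<1 .
\]
Define $q_0>P$ by $\pi\theta^{q_0}=1$. Every $z$ is a seed of size $C(1+[z])$. Repeating the step many times and summing a geometric series gives \eqref{claim}.

Now let $p\neq2$ be arbitrary again, let $\max\{1,P\}\le q<q_0$, and put
\[
d(x,z):=|\sigma-A(x,\xi)|\,(1+[z])^{q-P}.
\]
By \eqref{grow} there is $C_2$ such that $t:=|\sigma-A(x,\xi)|/(C_2(1+[z])^P)\le\frac12$. If $t=0$, take $\nu=\delta_z$. Otherwise split $z$ into $z_0:=(\xi,A(x,\xi))$, with weight $1-t$, and a point $z_1$, with weight $t$. Then $1+[z_1]\le C(1+[z])$, and $[z_0-z]^q\le Cd(x,z)$ because $r\ge1$. Apply \eqref{claim} to $z_1$. For the resulting laminate, $\int d\dd\nu$ is arbitrarily small and
\[
\int[w-z]^q\dd\nu(w)\le Cd(x,z)+Ct(1+[z])^q\le Cd(x,z).
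\]
So $d$ is a defect function.

\subsection{Existence of a solution}
For Theorem~\ref{T3} we put $u_0:=0$, $\Cc:=0$ and $\eps:=1$. In both cases we start from $u_0$ and $\tau_0:=0$, and construct test pairs $(\D u_j,\tau_j)$ inductively. We write
\[
z_j:=\big(\D u_j,\ f+\Cc(u_j)+\tau_j\big),\qquad I_j:=\int_\Omega d(x,z_j)\dx .
\]
If $I_j=0$, we stop. Otherwise we apply Proposition~\ref{P:step} to $z_j$, obtain $w=(\D v,\tau)$, and set $u_{j+1}:=u_j+v$ and $\tau_{j+1}:=\tau_j+\tau$. For small $\delta$,
\begin{equation}\label{iter}
I_{j+1}\le\tfrac34I_j,\qquad\kappa\int_\Omega[w]^q\dx\le2I_j,\qquad\|v\|_\infty\le2^{-j-1}\eps .
\end{equation}
This is immediate if $\Cc=0$. With the convective term, $z_{j+1}-(z_j+w)$ tends to zero uniformly as $\delta\to0$, while $\int[z_j+w]^q\dx$ stays bounded. By continuity and homogeneity of $d_0$,
\[
|d(x,z+\zeta)-d(x,z)|\le\eps'[z]^q+C(\eps')[\zeta]^q\qquad\text{for every }\eps'>0 .
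\]
So \eqref{iter} holds in this case as well.

Since $q\ge1$ and $r\ge1$, it follows from \eqref{iter} that $\D u_j$ converges in $L^q$, $\tau_j$ converges in $L^r$, and $u_j$ converges uniformly. In (II) and (III) we have $q>1$ and use Korn's inequality for compactly supported fields. In all cases $u_j\to u$ in $W^{1,q}_0$, the limit is admissible, and
\[
\|u-u_0\|_\infty\le\eps,\qquad\int_\Omega|\nabla(u-u_0)|^q\dx\le CI_0 .
\]
Let $\tau_\infty:=\lim\tau_j$. By Fatou's lemma, $d$ vanishes almost everywhere on the limit of $z_j$. Thus $f+\Cc(u)+\tau_\infty$ equals $a(x)S(\D u)$ in Theorem~\ref{T2} and $A(x,\nabla u)$ in Theorem~\ref{T3}. As $\int\tau_\infty\cdot\D\varphi\dx=0$ for all admissible $\varphi\in C_c^\infty(\Omega;\R^N)$, the map $u$ is a solution.

Finally, let $u_0=0$. Then $I_0\le C\int_\Omega|f|^r\dx$ in Theorem~\ref{T2}, and $I_0\le C\int_\Omega(1+|f|^r)\dx$ in Theorem~\ref{T3}. This gives the estimates. \qed

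\section{Proof of Theorem~\ref{T4}}\label{S:T4}

In this section $q=q_*$. Mollification preserves periodic pairs and their means. The left hand side of \eqref{key} is lower semicontinuous under almost everywhere convergence. The integrand on the right is continuous and bounded by $CT^{p-q}[z]^q$. So we may assume that $z$ is smooth. We truncate $z$ at a decreasing sequence of levels and show that a suitable integral does not increase along the way.

Fix $\eps\in(0,\omega/4)$. For $\lambda>0$ and $w=(\xi,\sigma)$ define
\begin{align*}
F_\lambda(w)&:=\frac1R\Big(\frac{k\xi}\lambda-\frac\sigma{\lambda^P}\Big),& G_\lambda&:=\{w:|F_\lambda(w)|\le1\},\\
\Nc_\lambda(w)&:=(c_*+\eps)\lambda^q-\lambda^{q-p}\xi\cdot\sigma,&\Lc_\lambda(w)&:=\Nc_\lambda(w)+bR\lambda^q\big(|F_\lambda(w)|-1\big).
\end{align*}
Note that
\begin{equation}\label{LL}
\Lc_\lambda(w)=\lambda^q\big(L(\xi/\lambda,\sigma/\lambda^P)+\eps\big).
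\end{equation}

\subsection{Comparison of levels}
We first show that there is $\theta\in(1,2]$, depending on $\eps$, with
\begin{equation}\label{one}
\Lc_\lambda\le\Nc_{\theta\lambda}\quad\text{on }G_{\theta\lambda},\qquad\text{for all }\lambda>0 .
\end{equation}
By homogeneity let $\theta\lambda=1$. For $w\in G_1$ put $X:=\frac12(k\xi-\sigma)$ and $Y:=\frac12(k\xi+\sigma)$. Then $|X|\le R/2$ and
\begin{equation}\label{XY}
k\,\xi\cdot\sigma=|Y|^2-|X|^2,\qquad\theta k\xi-\theta^P\sigma=(\theta+\theta^P)X+(\theta-\theta^P)Y .
\end{equation}
Minimizing over $|Y|$, we obtain
\begin{align*}
\theta^q(\Nc_1-\Lc_\lambda)&=(c_*+\eps)(\theta^q-1)+(\theta^p-\theta^q)\,\xi\cdot\sigma-b|\theta k\xi-\theta^P\sigma|+bR\\
&\ge(c_*+\eps)(\theta^q-1)-\frac{(\theta^p-\theta^q)R^2}{4k}-bR\Big(\frac{\theta+\theta^P}2-1\Big)-\frac{kb^2(\theta-\theta^P)^2}{4(\theta^p-\theta^q)} .
\end{align*}
By \eqref{cid}, the last line divided by $\theta-1$ tends to $q\eps>0$ as $\theta\to1$. This proves \eqref{one}.

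Next we observe that
\begin{equation}\label{two}
\Nc_{\lambda'}(w)\le\Nc_\lambda(w)\qquad\text{if }\lambda'\le\lambda,\quad w\in G_{\lambda'},\quad|F_\lambda(w)|=1 .
\end{equation}
Indeed, if $\xi\cdot\sigma\le0$, then $|F_\lambda(w)|$ is strictly decreasing in $\lambda$, which forces $\lambda'=\lambda$. If $\xi\cdot\sigma>0$, then $\Nc_\lambda(w)$ is increasing in $\lambda$, because $c_*>0$ and $q<p$.

\subsection{Nested truncation}
Let $M$ be a large constant depending only on $p$, and put $\lambda_j:=\theta^jMT$. We abbreviate $F_j:=F_{\lambda_j}$, and likewise $G_j$, $\Nc_j$ and $\Lc_j$. Since $T>[\bar z]$, we have $|F_j(\bar z)|<1$ for all $j\ge0$ if $M$ is large.

Choose $J$ so large that $z$ takes values in $G_J$, and put $z_J:=z$. Suppose that $j\geq 0$ and that $z_{j+1}=(\xi_{j+1},\sigma_{j+1})$ is a periodic pair in $L^2$ with mean $\bar z$. Apply Lemma~\ref{L:obst} to $F_j(z_{j+1})$, obtaining $v$ and $E_j$, and define
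\[
\xi_j:=\xi_{j+1}+\frac{R\lambda_j}k\nabla\dv v,\qquad\sigma_j:=\sigma_{j+1}-R\lambda_j^P(\Delta v-\nabla\dv v).
\]
Then $z_j=(\xi_j,\sigma_j)$ is again a periodic pair in $L^2$ with mean $\bar z$, and $F_j(z_j)=F_j(z_{j+1})+\Delta v$. Hence, almost everywhere,
\begin{equation}\label{trunc}
z_j\in G_j,\qquad|F_j(z_j)|=1\ \text{ in }E_j,\qquad z_j=z_{j+1}\ \text{ in }\T\setminus E_j .
\end{equation}
We have $\int_\T\xi_j\cdot\sigma_j\dx=\bar\xi\cdot\bar\sigma$ for every $j$. So the integrals of $\xi_j\cdot\sigma_j$ and $\xi_{j+1}\cdot\sigma_{j+1}$ over $E_j$ agree. Together with the last assertion of Lemma~\ref{L:obst}, this gives
\begin{equation}\label{kato}
\int_{E_j}\Nc_j(z_j)\dx=\int_{E_j}\Nc_j(z_{j+1})\dx\le\int_{E_j}\Lc_j(z_{j+1})\dx .
\end{equation}

We define Borel functions $\Phi_j:G_j\to\R$ of at most quadratic growth by
\[
\Phi_0(w):=-\lambda_0^{q-p}\xi\cdot\sigma,\qquad
\Phi_{j+1}:=\begin{cases}\max\{\Phi_j,\Lc_j\}&\text{on }G_{j+1}\cap G_j,\\ \Lc_j&\text{on }G_{j+1}\setminus G_j .\end{cases}
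\]
By induction, for each $w\in G_j$ one of the following holds:
\begin{itemize}
\item[(A)] $w\in G_0$ and $\Phi_j(w)=\Phi_0(w)$;
\item[(B)] $w\in G_{i+1}$ and $\Phi_j(w)=\Lc_i(w)$ for some $0\le i<j$.
\end{itemize}
We have $\Phi_0\le\Nc_0$. Together with \eqref{one}, this shows that in both cases $\Phi_j(w)\le\Nc_l(w)$ for some $l\le j$ with $w\in G_l$. By \eqref{two}, therefore, $\Phi_j\le\Nc_j$ wherever $|F_j|=1$. Now \eqref{trunc} and \eqref{kato} yield
\[
\int_\T\Phi_j(z_j)\dx\le\int_{\T\setminus E_j}\Phi_j(z_{j+1})\dx+\int_{E_j}\Lc_j(z_{j+1})\dx\le\int_\T\Phi_{j+1}(z_{j+1})\dx .
\]
Combining these inequalities for $j=0,\dots,J-1$, we arrive at
\begin{equation}\label{chain}
-\bar\xi\cdot\bar\sigma\le\lambda_0^{p-q}\int_\T\Phi_J(z)\dx .
\end{equation}

\subsection{The pointwise bound}
It remains to show that for $w\in G_J$
\begin{equation}\label{point}
\lambda_0^{p-q}\Phi_J(w)\le-|\xi|^p\chi_{\{[w]<T\}}+C\,\E(w)[w]\min\Big\{1,\Big(\frac T{[w]}\Big)^{p-q}\Big\}+C\eps T^{p-q}[w]^q,
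\end{equation}
with $C=C(p)$. Inserting this into \eqref{chain} and letting $\eps\to0$ gives \eqref{key}.

By the first identity in \eqref{XY} and a dilation, we have $\xi\cdot\sigma\ge C^{-1}(|\xi|^2+|\sigma|^2)-C$ on $G_\lambda$ for $1\le\lambda\le2$. Also $L(0)=-\omega$. Hence there is $M_0=M_0(p)\ge1$ such that, on these sets,
\[
\xi\cdot\sigma\ge0\ \text{ if }[w]>M_0,\qquad L(w)\le-\frac\omega2\ \text{ if }[w]\notin[M_0^{-1},M_0].
\]
Moreover, $L$ is locally Lipschitz and $L(\xi,S(\xi))\le0$ by Lemma~\ref{L:alg}. Thus
\[
L(w)\le C\E(w)\quad\text{if }[w]\le M_0 .
\]
We require $M\ge M_0$ and $M^p\omega\ge4$.

In case (A), the left hand side of \eqref{point} equals $-\xi\cdot\sigma\le-|\xi|^p+\E(w)[w]$. This suffices if $[w]\le M_0\lambda_0$, because $\lambda_0=MT$. If $[w]>M_0\lambda_0$, then $-\xi\cdot\sigma\le0$ and $[w]>T$, so \eqref{point} holds again.

In case (B), we use \eqref{LL} with $\lambda=\lambda_i\ge MT$. The point $(\xi/\lambda,\sigma/\lambda^P)$ lies in $G_\theta$ and has size $[w]/\lambda$. If $[w]/\lambda\notin[M_0^{-1},M_0]$, then
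\[
\lambda_0^{p-q}\Phi_J(w)\le-\frac\omega4\lambda_0^p\le-T^p\le-|\xi|^p\chi_{\{[w]<T\}} .
\]
Otherwise $[w]\ge\lambda/M_0\ge T$, and $\lambda$ is comparable to $[w]$. Then
\[
\lambda_0^{p-q}\Phi_J(w)\le CT^{p-q}\big(\E(w)[w]^{q-P}+\eps[w]^q\big).
\]
Since $q-P=1-(p-q)$, this is \eqref{point}. \qed

\section{Proof of Corollary~\ref{C1}}\label{S:C}

Extend $\mu$ by zero, and let $w$ be its convolution with the fundamental solution of the Stokes system in $\R^n$. Then $\dv w=0$. The gradient of the fundamental solution is bounded by $C|x|^{1-n}$ and $r<\frac n{n-1}$, so $\nabla w\in L^r(\Omega)$. For solenoidal $\varphi\in C_c^\infty(\Omega;\R^n)$,
\[
\int_\Omega2\D w\cdot\D\varphi\dx=\int_\Omega\nabla w\cdot\nabla\varphi\dx=\int_\Omega\varphi\cdot{\rm d}\mu .
\]
The claim follows from Theorem~\ref{T2} with $f:=2\D w$ and $u_0:=0$. \qed

\end{document}
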